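\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\An}{\mathbb A}
\newcommand{\Pb}[1]{{\bf P}\bigl[#1\bigr]}
\newcommand{\E}{{\bf E}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\mathcal}
\newcommand{\eps}{\epsilon}

\title{A discrete random geometry\\ beyond the $c=1$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the graph distance in the random dyadic subdivision of Gwynne, Holden, Pfeffer and Remy, multiplied by a pure power of the mesh parameter, converges to the Liouville quantum gravity metric. This holds for every central charge $c<25$. The main point is the range $1<c<25$, where the KPZ equation for the dimension of the plane has no real solution and the limiting metric has a dense set of points at infinite distance. To our knowledge, these are the first random planar graphs shown to converge to the Liouville metric in this range.
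\end{abstract}

\section{Introduction}

Two dimensional quantum gravity should be a random metric which is a limit of random discrete geometries, and in which dimensions obey the formula of Knizhnik, Polyakov and Zamolodchikov~\cite{KPZ}. Benjamini and Schramm~\cite{BS} proved the formula for a random metric on an interval, at a time when no such metric was available in the plane. The planar metric has since been constructed from the Gaussian free field. It depends on one parameter $Q>0$, or equivalently on the central charge $c=25-6Q^2$, and the KPZ formula for it reads
\begin{equation}\label{e.KPZ}
\zeta_0=\xi Q\,\zeta-\tfrac12\,\xi^2\zeta^2 .
\end{equation}
Here $\zeta_0$ and $\zeta$ are the Hausdorff dimensions of a deterministic set in the Euclidean metric and in the random metric, and $\xi=\xi(Q)$; see~\cite{GP,Pf}.

When $c>1$, that is, $Q<2$, equation~\eqref{e.KPZ} has no real solution for $\zeta_0=2$. This is the $c=1$ barrier. Beyond it there is no Liouville area measure. Ding and Gwynne~\cite{DGtight,DGuniq} showed that there is nevertheless a canonical metric. Typical points are at finite distance in it, but a dense set of singular points is at infinite distance from everything else.

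What has been missing beyond the barrier is the discrete side. Gwynne, Holden, Pfeffer and Remy~\cite{GHPR} proposed a model, which adapts the square subdivision of Duplantier and Sheffield~\cite{DS}. One splits a dyadic square into four until the exponential of the field around it, multiplied by the $Q$'th power of its side, drops below $\eps$. For $Q<2$ the splitting never stops at some points, so a bounded region may contain infinitely many squares. Ang, Park, Pfeffer and Sheffield~\cite{APPS} showed that weighting a variant of this model by a power of a Laplacian determinant changes $c$ in the way that physics predicts. The question whether the graph distance has a scaling limit goes back to~\cite{GHPR}.

In this paper we answer it. For every $Q>0$, the graph distance multiplied by $\eps^{\xi}$ converges in probability to a constant multiple of the Liouville metric. No subsequence and no unspecified normalizing function is needed.

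The earlier scaling limits of this kind that we know of all have $c\le1$. Uniform maps, for which $c=0$, were treated by Le Gall~\cite{LG} and Miermont~\cite{Mi}, and their limit was identified by Miller and Sheffield~\cite{MS}. Recent preprints~\cite{OA1,OA2} treat Fortuin--Kasteleyn and spanning tree maps, for which $-2\le c\le1$. Ding and Dunlap~\cite{DD} obtained subsequential limits of Liouville graph distance for $c<1$. For $1<c<25$, the convergence theorem of~\cite{DGuniq} concerns Liouville first passage percolation. That is a continuum approximation, in which adding a constant to the field multiplies distances by an exact factor. Graph distances have no such property, an obstacle pointed out in~\cite{DFGPS}.

Our proof borrows several ideas. Comparing two metrics through annuli at many scales comes from Gwynne and Miller~\cite{GMlocal}, and comparing an approximation with its intended limit in this way from~\cite{DGconst}. The plan of showing that two optimal Lipschitz constants agree, by shifting the field so that a geodesic meets a shortcut, is from~\cite{GM}. We use it in a counting form, as in~\cite{DGuniq}; a precursor is~\cite{BK}. One covering argument is a version of mean porosity~\cite{KR}. Two things are different here. First, we compare the metrics along all paths, and allow a point to be surrounded instead of being reached. This yields an induction with summable losses, although no modulus of continuity is available. Second, we lower the field only in a very thin neighborhood of paths that are already present, so that the graph distance need not respond to the shift in any exact way.

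\medskip

Section~\ref{s.setup} defines the model and the metric. The main theorem is stated in Section~\ref{s.limit}, where we also compare the two distances up to constants. Section~\ref{s.const} shows that the constants agree and completes the proof. Two background lemmas, both essentially known, are proved in an appendix.

\section{Setup}\label{s.setup}

Fix $Q>0$. Let $B(z,r)$ denote an open disk, and let $g_r(z)$ be the average of a field $g$ over its boundary. Let $h$ be the whole plane Gaussian free field, with covariance $-\log|x-y|$ modulo constants, normalized by $h_{50}(0)=0$. The choice of this circle is only a convenience.

A closed dyadic square $S$, with side $|S|$ and center $v_S$, is a \emph{cell} of $g$ if
$$
g_{|S|/2}(v_S)+Q\log|S|\le0 .
$$
Two cells are adjacent if their intersection contains a segment. For $X,Y\subset\C$, let $N_g(X,Y)$ be the least number of cells in a chain of adjacent cells, the first meeting $X$ and the last meeting $Y$. We take $g=h+s$, where $s\to\infty$. Every cell then lies in a maximal one. The maximal cells form the subdivision of~\cite{GHPR} with $\eps=e^{-s}$, and $N_g-1$ is its graph distance.

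We often use \emph{monotonicity}: a cell remains a cell when the field is lowered. Also, for fixed $R$ and $\delta$, a Gaussian union bound shows that with probability tending to $1$ all the cells of $h+s$ that meet $B(0,R)$ have side less than $\delta$.

The following theorem collects what we need about the Liouville metric. It is due to~\cite{DDDF,DFGPS,GM} for $Q>2$ and to~\cite{DGtight,DGS,Pf,DGuniq} in general. A continuum is a compact connected set with more than one point.

\begin{theorem}\label{t.bg}
There are $\xi=\xi(Q)>0$ and a measurable map $g\mapsto D_g$ such that the following hold a.s.\ when $g$ is $h$ plus a continuous function.
\begin{enumerate}
\item $D_g:\C^2\to[0,\infty]$ is a lower semicontinuous length metric. Compact sets at finite distance are joined by a geodesic.
\item Lengths of paths in an open set $U$ are determined by $g|_U$. For all continuous $f$, the $D_{g+f}$-length of a path is the integral of $e^{\xi f}$ with respect to $D_g$-length.
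\item For fixed $r>0$ and $z\in\C$, we have $D_g(z+r\,\cdot,z+r\,\cdot)=D_{g(z+r\cdot)+Q\log r}$.
\end{enumerate}
Moreover, if $X,Y$ are disjoint continua in a connected open set $U$, then the $D_h$-distance from $X$ to $Y$ along paths in $U$ has finite moments of all positive and negative orders.
\end{theorem}

Gluing crossings of rectangles shows that the length of a shortest circuit around a fixed annulus also has all moments. In a bounded region, the paths of Euclidean diameter at least $\delta$ have lengths bounded away from $0$. By scaling, $D_h(X,\partial B(0,R))\to\infty$ as $R\to\infty$ for bounded $X$. Below, ``diameter'' and ``within distance'' always refer to the Euclidean metric.

\medskip

A \emph{network} is a connected union of finitely many paths. In a \emph{$D$-network} the paths have finite $D_g$-length, and the \emph{size} is the sum of these lengths. A \emph{cell network} avoids all points with two dyadic coordinates and is covered by finitely many cells of side at most $1/8$. Its size is the least number of such cells. Two cells that share a point of a cell network are adjacent, so a cell network meeting $X$ and $Y$ has size at least $N_g(X,Y)$.

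A \emph{cell path} is a path that avoids those same points and stays in a single cell of side at most $1/8$ between any two consecutive integer times. Its \emph{length} is its duration, which may be any real number. A cell path of length $\tau$ is a cell network of size at most $\tau+2$. A chain of $m$ small cells carries a cell path of length $m$.

The \emph{filling} of a network is the complement of the unbounded component of its complement.

\begin{lemma}\label{l.fill}
(a) Suppose that the fillings of finitely many networks have a connected union. Then some of these networks have a connected union, and each of the original fillings lies in the filling of one of the selected networks.

(b) Suppose that a circuit is cut into pieces of diameter at most $2\eta$, and that the endpoints of each piece lie in the filling of a network within distance $\eta$ of that piece. Then some of these networks form a network whose filling contains all the points that are enclosed by the circuit and are at distance more than $3\eta$ from it.
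\end{lemma}

An \emph{$\eta$-bridge} for a path $P$ is a finite family of networks of one kind, each of diameter at most $\eta$ and within distance $\eta$ of $P$, whose fillings have a connected union containing both endpoints of $P$. Its size is the sum of their sizes. Bridges can be concatenated, and Lemma~\ref{l.fill} turns a bridge into a single network.

\medskip

Set $r_k:=2^{-7k}$, and let $z_k(x)$ be a point of $r_k\Z^2$ nearest to $x$. Put
$$
\An:=\{10\le|w|\le30\},\qquad V_0:=\{5<|w|<55\},\qquad V:=\{3<|w|<60\}.
$$
The \emph{height} of a field is $t(g):=g_{50}(0)$. For $z\in r_k\Z^2$ let
$$
g^{k,z}:=g(z+r_k\,\cdot)+Q\log r_k .
$$
The map $w\mapsto z+r_kw$ carries the metric of $g^{k,z}$, and its cells of side at most $1$, to those of $g$. We refer to the pair $(k,z)$ as an \emph{annulus}, and call $a:=\exp(\xi\, t(g^{k,z}))$ its \emph{weight}. When $g=h+s$, the field $g^{k,z}-t(g^{k,z})$ has the law of $h$.

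The next lemma is a form of the annulus iteration lemma of~\cite{GMlocal} in which the events may depend on the height. Given $R$, we write $h'$ for the free field normalized on a fixed circle about $0$ of radius larger than $R+1$.

\begin{lemma}\label{l.scales}
There are $p\in(0,1)$ and $L$, depending only on $Q$, with the following property. Let $E$ be a set of fields on $V$ such that $\Pb{h+t\in E}\ge1-p$ for all $t\in\R$. Let $g=h'+s$, and let $n$ be large, depending only on $R$ and the normalization. Then with probability at least $1-e^{-n}$, for every $x\in B(0,R)$,
\begin{enumerate}
\item $g^{k,z_k(x)}\in E$ for at least $0.9\,n$ scales $k\in(n,2n]$, and
\item $|t(g^{k,z_k(x)})-s|\le Ln$ for all $k\in(n,2n]$.
\end{enumerate}
\end{lemma}

Fix $p$ from now on. Enlarge $L$ so that for $s\ge Ln$, outside an event of probability $e^{-n}$, no cell with side in $[r_{2n}/8,1/8]$ meets $B(0,R+1)$.

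Call a field $g$ \emph{regular} if the following hold, with lengths measured in units of $e^{\xi t(g)}$. Every path in $V_0$ of diameter at least $1$ has length at least $1/A$. There is a circuit around $0$ in $\{22<|w|<28\}$ of length at most $A$. Finally, $g_{1/16}(v_S)\le t(g)+A$ for the dyadic squares $S$ of side $1/8$ that meet $\An$. Fix $A\ge1$ so that $h$ is regular with probability at least $1-p/2$. Regularity is unaffected by adding a constant.

\begin{lemma}\label{l.cap}
For large $n$, the following holds with probability at least $1-e^{-n}$. If $x$ lies on a path in $B(0,R)$ of diameter at least $r_n$ and $D_g$-length $T$, then some annulus $(k,z_k(x))$ with $k\in(n,2n]$ is regular and has weight at most $2AT/n$. In particular, there is a circuit in $B(x,r_n)$ that encloses $B(x,20\,r_{2n})$ and has length at most $2A^2T/n$.
\end{lemma}

\begin{proof}
The path crosses at least $n/2$ disjoint regular annuli around $x$, and crossing one of weight $a$ takes length at least $a/A$.
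\end{proof}

We call this circuit an \emph{$n$-cap} at $x$.

\section{The scaling limit}\label{s.limit}

\begin{theorem}\label{t.main}
For every $Q>0$ there is a constant $\kappa\in(0,\infty)$ such that
\begin{equation}\label{e.main}
e^{-\xi s}\,N_{h+s}(X,Y)\longrightarrow\kappa\,D_h(X,Y)
\qquad\text{in probability as }s\to\infty,
\end{equation}
whenever $X,Y$ are two distinct deterministic points or two disjoint deterministic continua. Moreover, $e^{-\xi s}N_{h+s}\to\kappa D_h$ in probability in the topology of lower semicontinuous functions on $\C^2$.
\end{theorem}

The last topology is the one used in~\cite{DGtight,DGuniq}. In it, $f_j\to f$ if $\liminf f_j(x_j,y_j)\ge f(x,y)$ whenever $(x_j,y_j)\to(x,y)$, and if for each $(x,y)$ some such sequence has $f_j(x_j,y_j)\to f(x,y)$. Uniform convergence has no meaning when $Q<2$, because of the singular points. The theorem shows in particular that the distance exponent of the subdivision exists and equals $\xi$. It also shows that the limit retains no trace of the dyadic grid. We do not determine $\kappa$ or a rate of convergence.

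\medskip

The proof treats two comparisons together. Given $K>0$, each has \emph{source} paths $P$, \emph{target} networks $W$, and a notion of \emph{cost}.
\begin{itemize}
\item[$(+)$] Sources are paths of finite $D_g$-length, and targets are cell networks. The costs are $\len(P)$ and $\size(W)/K$.
\item[$(-)$] Sources are cell paths, and targets are $D$-networks. The costs are $K\len(P)$ and $\size(W)$.
\end{itemize}
Say that $g$ is \emph{$K$-good} if for every source path $P\subset\An$ of diameter at least $1$ and cost at most $3Ae^{\xi t(g)}$ there is a target network $W$ within distance $1$ of $P$, whose filling contains the endpoints of $P$, such that
$$
\size(W)\le K\len(P).
$$
In both cases this inequality says that $W$ costs no more than $P$. Goodness depends only on $g|_V$, and it persists when $K$ increases.

The following lemma passes goodness from lower heights to higher ones with almost no loss. Its implied constants depend only on $Q$.

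\begin{lemma}\label{l.step}
Fix $R$, let $n$ be large, and let $s\ge Ln$. Suppose that
$$
\Pb{h+t\text{ is $K$-good}}\ge1-p/2\qquad\text{for all }t\in[s-Ln,s-1].
$$
Then the following holds for $g=h'+s$ with probability at least $1-2e^{-n}$. Every source path $P\subset B(0,R)$ of diameter at least $r_n$ and cost $T\le\sqrt n\,e^{\xi s}$ has an $r_n$-bridge of cost at most $(1+O(n^{-3}))\,T$. Also, for each $x\in P$ the disk $B(x,r_{2n})$ lies in the filling of a target network in $B(x,r_n/2)$ of cost $O(T/n)$.
\end{lemma}

\begin{proof}
Measure costs and weights in units of $e^{\xi s}$. Let $E$ consist of the regular fields $g$ such that either $t(g)<s-Ln$ or $g-(t(g)-s+1)_+$ is $K$-good. Assume the event of Lemma~\ref{l.scales} for $E$, and the bound on cell sizes that follows that lemma. Call an annulus \emph{sound} if $g^{k,z}\in E$, and \emph{usable} if in addition its height is at most $s-1$. We record two facts about a sound annulus $(k,z)$ of weight $a$.

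First, a source path in $z+r_k\An$ of diameter at least $r_k$ costs at least $\min(a,e^{-\xi})/A$. In case $(+)$ this is regularity. In case $(-)$, lower the field until its height is at most $s-1$. The path remains a cell path. If its cost were too small, goodness applied to a subpath would give a $D$-network of diameter at least $r_k$ that violates regularity.

Second, if the annulus is usable, then $B(z,31r_k)$ contains a target network of cost at most $Aa$ whose filling contains $\overline B(z,18r_k)$. We call it the \emph{cover} of the annulus. In case $(-)$ take the circuit given by regularity. In case $(+)$ cut that circuit into pieces of diameter between $r_k$ and $2r_k$, and use goodness and Lemma~\ref{l.fill}(b).

Parametrize $P$ by cost on $[0,T]$. Fix a time $\tau$ and put $x=P(\tau)$. On one side of $\tau$ the path gets to distance $r_n/2$ from $x$. On that side it crosses each annulus $(k,z_k(x))$, $n<k\le2n$, from radius $10r_k$ to radius $13r_k$, and these crossings are disjoint. Since $T\le\sqrt n$, only $O(\sqrt n)$ of these annuli are sound but not usable. Thus at least $n/2$ are usable, and one of those has weight at most $2AT/n$. Its cover gives the second assertion.

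Call a closed time interval \emph{cheap} if the corresponding subpath has an $r_n$-bridge of cost at most the length of the interval. We shall cover most of $[0,T]$ by cheap intervals with disjoint interiors.

\smallskip
\emph{Times at which many weights are equal.} Call an interval \emph{slow} if it is a maximal interval spent in $\overline B(z,18r_k)$, for a usable annulus $(k,z)$ of weight $a$, and has length at least $2Aa$. There are finitely many slow intervals. Let $\Omega$ be their union. Each component of $\Omega$ is a union of slow intervals with overlap at most $2$, and each of these has a cover costing at most half its length. Hence the components of $\Omega$ are cheap.

Suppose that $4A^2$ or more of the usable annuli around $P(\tau)$ have weights in one dyadic range $[2^i,2^{i+1})$. The crossings of all of them take place inside the outermost one, so $\tau$ is interior to a slow interval (relative to $[0,T]$). Therefore, when $\tau$ is not interior to $\Omega$,
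\begin{equation}\label{e.spread}
\text{the usable weights around $P(\tau)$ meet at least $n/(8A^2)$ dyadic ranges.}
\end{equation}

\emph{Cheap intervals near every time.} Consider a usable annulus around $P(\tau)$, of weight $a$. We claim that $[\tau-3Aa,\tau+3Aa]$ contains an interval made of three consecutive parts, each of length at least $a/A$, such that every subinterval containing the middle part is cheap. Let $J$ be the interval from $\tau$ to the end of the crossing. If $|J|\le3Aa$, split the crossing when it first reaches the radii $11r_k$ and $12r_k$, and use goodness. Otherwise, split into thirds the subinterval of $J$ of length $3Aa$ adjacent to $\tau$, and use the cover.

Call a cheap interval \emph{admissible} if its endpoints are not interior to $\Omega$ and its length is at least $a_{\min}/A$. Here $a_{\min}$ is the least weight of the annuli under consideration. Select admissible intervals one at a time, each having interior disjoint from the earlier ones and length at least half the supremum of those available. The process terminates. Every admissible interval overlaps a selected one of at least half its length. In particular, each component of $\Omega$ is contained in a selected interval.

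In the claim, either both outer parts contain points outside $\Omega$, which produces an admissible interval, or one of them lies in a component of $\Omega$. Either way,
\begin{equation}\label{e.hole}
\text{a selected interval of length at least $a/(2A)$ meets $[\tau-3Aa,\tau+3Aa]$.}
\end{equation}

\emph{The remaining times.} Let $F$ be the closure of the set of times not covered by the selected intervals. Decompose each selected interval dyadically toward its two endpoints, and let $\ev H$ be the resulting family of intervals. Their interiors are disjoint. For a large constant $\Lambda=\Lambda(A)$, set $\Phi:=\sum_{H\in\ev H}1_{\Lambda H}$, where $\Lambda H$ is the concentric dilation of $H$. If $\psi\ge0$ and $\ev M$ is the Hardy--Littlewood maximal operator, then
$$
\int\psi\,\Phi\le\Lambda\int_0^T\ev M\psi\le O(1)\,\|\psi\|_{3/2}\,T^{1/3}.
$$
So $\int\Phi^3=O(T)$.

Let $\tau\in F$, and let $a$ be the least usable weight around $P(\tau)$. By~\eqref{e.hole}, each usable weight $a'$ gives an $H\in\ev H$ of length comparable to $a'$ at distance $O(a')$ from $\tau$. By~\eqref{e.spread}, it follows that $\Phi\ge n/O(1)$ on $(\tau-a,\tau+a)$. This interval contains a relatively open interval $J(\tau)\ni\tau$, of length at least $a/A$, during which $P$ stays in the filling of a cover of cost at most $Aa$. Choose finitely many of the $J(\tau)$ that cover $F$ with overlap at most $2$. The total cost of their covers is at most
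$$
2A^2\,\bigl|\{\Phi\ge n/O(1)\}\bigr|=O(n^{-3})\,T .
$$
These covers and the bridges of the selected intervals form the required bridge.
\end{proof}

In each of the two cases, let $K_\pm$ be the infimum of those $K$ for which $\Pb{h+s\text{ is $K$-good}}\ge1-p/2$ for all large $s$.

\begin{theorem}\label{t.compare}
The following hold in both cases.

(a) $K_\pm<\infty$.

(b) If $0<K<K_\pm$, then there is an $\ell$ such that every interval of length $\ell$ in $[0,\infty)$ contains an $s$ with $\Pb{h+s\text{ is not $K$-good}}>p/2$.

(c) Fix $K>K_\pm$ and $R,T,\eta>0$, and let $g=h+s$. With probability tending to $1$, every source path $P\subset B(0,R)$ of diameter at least $\eta$ and length at most $Te^{\xi s}$ has an $\eta$-bridge of size at most $K\len(P)$, and each of its subpaths $P'$ has an $\eta$-bridge of size at most $K\len(P')+\eta e^{\xi s}$.

(d) In (c), if $P$ is a circuit, then there is also a target network within distance $\eta$ of $P$, of size at most $K\len(P)$, whose filling contains the points enclosed by $P$ at distance more than $\eta$ from it.
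\end{theorem}

\begin{proof}
Suppose that $n$ is large, $s_0\ge0$, and $h+s$ is $K$-good with probability at least $1-p/2$ for all $s\in[s_0,s_0+Ln]$. For $j=0,1,\dots$ in turn, apply Lemma~\ref{l.step} to the heights in $s_0+Ln+(j,j+1]$, with $R=31$, $h'=h$ and $n+\lfloor j/L\rfloor$ in place of $n$. The losses are summable, and we get
\begin{equation}\label{e.iter}
K_\pm\le\bigl(1+O(n^{-2})\bigr)K .
\end{equation}
This proves (b).

For (a), it suffices to find a $K$ that works on a bounded interval $[0,s_1]$. In case $(-)$, a cell path of diameter $1$ has length at least $1$, so goodness is vacuous when $K>3Ae^{\xi s_1}$. In case $(+)$, use Lemma~\ref{l.cap} with $n$ very large in terms of $s_1$. Each point of a path that has to be tested then has a regular annulus around it of height at most $-A$. In such an annulus all the dyadic squares of side $r_k/8$ meeting $z+r_k\An$ are cells, and they contain a circuit. There are $O(r_{2n}^{-2})$ annuli in all. So Lemma~\ref{l.fill}(a) gives a cell network of size $O(r_{2n}^{-2})$, while the length of the path is bounded below with high probability.

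For (c), apply Lemma~\ref{l.step} with a constant between $K_\pm$ and $K$, and with $n$ large but fixed. Subpaths of diameter less than $r_{2n}$ are handled by the second assertion of the lemma. The other subpaths are handled by the first, with $2n+1$ in place of $n$. This gives (c) for $h'$. Now $h-h'$ is a random constant. Round it up in case $(+)$, or down in case $(-)$, to a multiple of a small number. Monotonicity then gives (c) for $h$. Part (d) follows from (c) and Lemma~\ref{l.fill}(b), by cutting the circuit into pieces of diameter between $\eta/4$ and $\eta/2$.
\end{proof}

\section{The two constants agree}\label{s.const}

\begin{theorem}\label{t.equal}
$K_+K_-\le1$.
\end{theorem}

Until this is proved, assume that $K_+K_->1$. Put $\kappa:=K_+$, and fix $\theta$ with $1/K_-<\theta<\kappa$. We shall find cell paths that beat the ratio $\kappa$, and show that $D$-geodesics can be made to follow them.

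A \emph{shortcut} for $g$ is a cell path $P\subset\An$, with endpoints at distance at least $1$, that has the following property. If $P'$ is a subpath with endpoints at distance at least $1/4$, and $W$ is a $D$-network within distance $1$ of $P$ whose filling contains these endpoints, then
\begin{equation}\label{e.short}
\len(P')\le\theta\,\size(W).
\end{equation}
The existence of a shortcut depends only on the field in $B(0,33)$.

\begin{lemma}\label{l.short}
There are a power of two $\delta_0<1/50$ and a finite set $Z\subset\delta_0\Z^2\cap\{16<|w|<24\}$ with the following property. For all large $t$, with probability at least $1-p/2$, one of the fields $h(z+\delta_0\,\cdot)+Q\log\delta_0+t$, $z\in Z$, has a shortcut.
\end{lemma}

\begin{proof}
Use units of $e^{\xi s}$, and choose $m>0$ so that with probability $1-p/8$ all paths in $B(0,33)$ of diameter at least $1/4$ have length at least $m$. Take $K<K_-$ close to $K_-$, and let $s$ be a large height given by Theorem~\ref{t.compare}(b). Suppose that $P$ witnesses the failure of $K$-goodness. Given $P'$ and $W$ as above, bridge the two remaining parts of $P$ by Theorem~\ref{t.compare}(c), with constant $K_-+\eta$. Since $P$ is a witness,
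$$
\size(W)+(K_-+\eta)\bigl(\len(P)-\len(P')\bigr)+2\eta>K\len(P).
$$
Here $\len(P)\le3A/K$ and $\size(W)\ge m$. So~\eqref{e.short} holds if $K_--K$ and $\eta$ are small enough, and a subpath of $P$ is a shortcut. Thus $h+s$ has a shortcut with probability at least $p/4$, for a set of heights $s$ with bounded gaps.

In $B(0,50)$, the field $h$ is a zero boundary free field $h^0$ plus an independent harmonic function that vanishes at $0$. Hence for each of these $s$ there is a deterministic harmonic function $u$, bounded on $B(0,45)$ by a constant independent of $s$, such that $h^0+u+s$ has a shortcut with probability at least $p/8$. The Cameron--Martin theorem now gives the following. If $u'$ is harmonic, $u'(0)$ is large, and $|u'-u'(0)|\le M$ on $B(0,45)$, then $h^0+u'$ has a shortcut with probability at least some $p_1(M)>0$.

Take many disjoint disks $B(z,50\delta_0)$, $z\in Z$, and condition on the field outside them. The fields inside become independent. By Markov's inequality, there is an $M$ not depending on $Z$ such that, with probability $1-p/4$, at least half of the rescaled harmonic parts satisfy the above bound. Choose $Z$ large, and then $t$ large.
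\end{proof}

Let $g=h+s$. Given disjoint continua $X,Y$, say that $g$ \emph{gains $b$ at} an annulus $(k,z)$ of weight $a$ if every $D_g$-geodesic from $X$ to $Y$ has a subpath $\gamma\subset B(z,31r_k)$ with a $100r_k$-bridge of cell networks of size at most $\kappa\len(\gamma)-ba$. Write $(\cdot,\cdot)_\nabla$ for the Dirichlet inner product.

\begin{lemma}\label{l.force}
There are a set $E$ as in Lemma~\ref{l.scales}, a finite family $\ev F$ of nonpositive Lipschitz functions supported in $\{10<|w|<31\}$, and positive constants $b,A',M$ with the following property. Fix $k$ and $X,Y$. With probability tending to $1$ as $s\to\infty$, for every $z\in r_k\Z^2\cap B(0,41)$ with $g^{k,z}\in E$, writing $a$ for the weight:
\begin{enumerate}
\item Paths in $z+r_kV_0$ of diameter at least $r_k$ have length at least $a/A'$. There is a circuit of length at most $A'a$ around $z$, between the radii $35r_k$ and $40r_k$. Also, $|(g^{k,z},f)_\nabla|\le M$ for all $f\in\ev F$.
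\item If $X$ and $Y$ are outside $B(z,100r_k)$ and a $D_g$-geodesic between them meets $B(z,r_k)$, then for some $f\in\ev F$ the field $g+f((\cdot-z)/r_k)$ gains $b$ at $(k,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that the annulus is the unit one, and use its weight as the unit of length and size. We first list the conditions that define $E$. They all depend only on the field in $V$. Constants are chosen in the order given, so that (i)--(v) together fail with probability at most $p/2$.

Let $\ev R(\delta,A^*)$ be the event that all paths in $V_0$ of diameter at least $\delta$ have length at least $1/A^*$, and that there are circuits around $B(v,\delta)$ inside $B(v,2\delta)$, for $v\in(\delta/4)\Z^2$ with $7<|v|<53$, of total length at most $A^*$. On this event, Lemma~\ref{l.fill}(a) gives every path in $\An$ a \emph{shadow}. This is a $D$-network of size at most $A^*$, within distance $3\delta$ of the path, such that the $\delta/2$-disk about any point of the path is enclosed by one of its circuits. Let $\ev C(n)$ be the conclusion of Lemma~\ref{l.cap} for paths in $V_0$.

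(i) $\ev R(\delta_0/4,A')$ holds, where $A'\ge1$. There are a circuit $\Gamma_0$ around $0$ in $\{35<|w|<40\}$ and a path from radius $45$ to radius $25$, each of length at most $A'$.

(ii) $\ev C(n_1)$ holds, where $n_1$ is so large that $n_1$-caps on paths of length at most $2A'$ are shorter than $1/A'$. Put $\delta_1:=r_{2n_1}$.

By compactness, there is a $\delta_2<\min(\delta_0,\delta_1)/10$ with the following property. Let $|x_1|=|x_2|=30$ with $|x_1-x_2|\ge\delta_1$. Let $z'\in Z$, and let $u_1,u_2\in\overline B(z',30\delta_0)$ with $|u_1-u_2|\ge\delta_0$. Then there are paths $\ell_i$ from $u_i$ to $x_i$ at distance at least $\delta_2$ from each other, as follows. They leave $u_1,u_2$ in opposite directions along the line through these points, and continue straight until they exit $B(z',40\delta_0)$, never to return. They end with radial segments of length $\delta_2$, and otherwise stay in $\{12<|w|\le30-\delta_2\}$.

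(iii) $\ev C(n_2)$ and $\ev R(\delta_3/100,A'')$ hold, where $r_{n_2}<\delta_2/100$, $\delta_3:=r_{2n_2}$ and $A''\ge A'$. Define $A_1,\lambda,\eps$ by
$$
A_1:=2A''+2+2K_-\theta A',\qquad e^{-\xi\lambda}:=\frac1{4A_1A''},\qquad
\eps:=e^{-\xi\lambda}\min\Bigl(1,\frac{\kappa-\theta}{12\kappa A'}\Bigr).
$$

(iv) $\ev C(n_3)$ holds, where $r_{n_3}<\delta_3/100$ and $n_3$-caps on paths of length at most $2A_1$ are shorter than $\eps$. Put $\omega:=r_{2n_3}$.

Let $\ev F$ consist of the functions $-\lambda\min\bigl(1,(3-\dist(\cdot,\Sigma)/\omega)_+\bigr)$, where $\Sigma$ is a nonempty subset of $\omega\Z^2\cap\{11<|w|<30.5\}$.

(v) $|(g,f)_\nabla|\le M$ for all $f\in\ev F$.

(vi) For some $z'\in Z$, the field $g(z'+\delta_0\,\cdot)+Q\log\delta_0-\lambda$ has a shortcut.

By Lemma~\ref{l.short}, (vi) has probability at least $1-p/2$ at all heights above some $t_0$. Let $E$ be the set of fields that satisfy (i)--(vi) or have height less than $t_0$. For fixed $k$ and large $s$, the second alternative does not occur, with high probability. This gives part 1. For part 2 we also assume that the cells of $g-\lambda$ are small, and that the conclusions of Theorem~\ref{t.compare}(c,d) hold for $g$ and $g-\lambda$, with $\eta$ small compared to $\omega r_k$.

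\smallskip
\emph{The choice of $f$.} Let $U:=\overline B(0,30)$ and $m:=D_g(X,U)+D_g(Y,U)$. Since a geodesic from $X$ to $Y$ reaches $B(0,1)$,
\begin{equation}\label{e.margin}
D_g(X,Y)\ge m+2/A' .
\end{equation}
Let $x_1,x_2\in\partial U$ be the endpoints of geodesics from $X$ and from $Y$ to $U$. By (i), each of these geodesics has length at most $2A'$ after it first meets $\Gamma_0$. So $x_i$ has an $n_1$-cap $\Gamma_i^*$, which is shorter than $1/A'$ and encloses $B(x_i,\delta_1)$. By~\eqref{e.margin}, $|x_1-x_2|\ge\delta_1$.

Let $P$ be the shortcut from (vi), in the present coordinates, and let $u_1,u_2$ be its endpoints. It is a cell path for $g-\lambda$. Applying~\eqref{e.short} to a shadow of $P$ gives $\len(P)\le\theta e^{-\xi\lambda}A'$. Theorem~\ref{t.compare}(c), in case $(-)$ for $g-\lambda$, now gives a $D$-network $P^*$ within distance $\omega$ of $P$. It comes within $\omega$ of $u_1$ and $u_2$, and its $D_g$-size is at most $2K_-\theta A'$.

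Let $\Gamma_i$ be an $n_2$-cap at $x_i$. Remove from $\ell_i$ its last segment of length $\delta_3$, and take the shadow of the rest given by (iii). Let $H_i$ be the union of this shadow and $\Gamma_i$. Then $H_1\cup P^*\cup H_2$ is a $D$-network of size at most $A_1$, and $\dist(H_1,H_2)\ge\delta_2/2$. Let $\Sigma$ be the set of points of $\omega\Z^2$ within distance $\omega$ of $H_1\cup P\cup H_2$. Let $f\in\ev F$ be the corresponding function, $S$ its support, and $g':=g+f$. Then $f=-\lambda$ within distance $\omega$ of $H_1\cup P\cup H_2$, and $S$ lies within distance $4\omega$ of this set. Points of $S\setminus U$ are within $4\omega$ of $\Gamma_1\cup\Gamma_2$. Since the geodesics to $x_1,x_2$ cross $\Gamma_1,\Gamma_2$,
\begin{equation}\label{e.out}
D_g(X,S)\le D_g(X,U)-1/A'',\qquad D_g(Y,S)\le D_g(Y,U)-1/A''.
\end{equation}

\emph{The new geodesic follows $P$.} A $D_g$-geodesic from $X$ or $Y$ to $S$ ends outside $U$. It too has length at most $2A'$ after first meeting $\Gamma_0$. So its endpoint has an $n_3$-cap, which meets both the geodesic and $\Gamma_1\cup\Gamma_2$. Therefore
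$$
D_{g'}(X,Y)\le D_g(X,S)+D_g(Y,S)+\beta,\qquad \beta:=2A_1e^{-\xi\lambda}<1/A''.
$$
By~\eqref{e.margin}, every $D_{g'}$-geodesic from $X$ to $Y$ meets $S$. Let $\gamma_0$ be its part between the first and the last visit. Then $\gamma_0$ has $D_{g'}$-length at most $\beta$, and hence $D_g$-length at most $2A_1$. By~\eqref{e.out}, both its endpoints are outside $U$, so each is within $4\omega$ of $\Gamma_1$ or $\Gamma_2$. They are not near the same $\Gamma_i$. Otherwise the two outer parts of the geodesic, whose $D_g$-lengths sum to at most $m$, would both meet $\Gamma_i^*$, contrary to~\eqref{e.margin}.

As $\beta<1/A''$, every subpath of $\gamma_0$ of diameter $\delta_3/100$ meets $S$. Take a subpath that runs from distance $\delta_2/10$ from $H_1$ to distance $\delta_2/10$ from $H_2$, in either direction, without coming closer to either set. It must stay within distance $\delta_3/100+4\omega$ of $P$. Near $P$, the sets $H_1,H_2$ follow rays that are at least $\delta_0$ apart, so the endpoints of this subpath are at least $3\delta_0/4$ apart. Trim it slightly to get a path $\gamma$ with endpoints $y_1,y_2\in S$. Then there are points $v_i\in P$ with $|v_i-y_i|\le4\omega$ and $|v_1-v_2|\ge\delta_0/2$.

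\smallskip
\emph{The gain.} Let $P'$ be the subpath of $P$ between $v_1$ and $v_2$. The union of $\gamma$ and the $n_3$-caps at $y_1,y_2$ is a $D$-network within distance $\delta_0$ of $P$, whose filling contains $v_1,v_2$. Write $\len'$ for $D_{g'}$-length. Since $f\ge-\lambda$, \eqref{e.short} gives
$$
\len(P')\le\theta\bigl(\len'(\gamma)+2\eps\bigr).
$$
The path $P'$ is a cell path for $g'$, because $f=-\lambda$ on its cells. By Theorem~\ref{t.compare}(d), each of the two caps can be replaced by a cell network for $g$, of size at most $2\kappa\eps$, whose filling contains $y_i$ and $v_i$. By monotonicity these are cell networks for $g'$. Together with $P'$ they form a bridge for $\gamma$ of size at most $\theta\len'(\gamma)+6\kappa\eps+o(1)$. Finally, $\len'(\gamma)\ge e^{-\xi\lambda}/A'$ by (i). So we may take $b:=(\kappa-\theta)e^{-\xi\lambda}/(3A')$.
\end{proof}

Let $X,Y$ be disjoint dyadic squares of side at most $1$ that meet $\An$. For $g=h+s$, let $\ev A_s(\delta)$ be the event
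$$
N_g(X,Y)\ge(\kappa-\delta)\,D_g(X,Y),\qquad
D_g(X,Y)\le(\tfrac12+\delta)\,D_g\bigl(X,\partial B(0,40)\bigr).
$$
The second condition keeps geodesics away from the circle on which $h$ is normalized. Set $\varphi(\delta):=\limsup_{s\to\infty}\Pb{\ev A_s(\delta)}$.

\begin{lemma}\label{l.rare}
For every $j$ we have $\varphi(\delta)=O(\delta^j)$ as $\delta\to0$, uniformly in $X$ and $Y$.
\end{lemma}

\begin{proof}
We show that for $\delta\le\min(1/8,\kappa/4)$,
\begin{equation}\label{e.rec}
\varphi(\delta)\le O(\delta)\,\varphi(2\delta),
\end{equation}
with a constant that does not depend on $X,Y$. Iterating this bound a fixed number of times proves the lemma.

Write $D:=D_g(X,Y)$, and fix a geodesic $\gamma$ from $X$ to $Y$, the same for all $s$. Let $\eps_0$ be a small constant multiple of $\delta$. We let $s\to\infty$ first and $n\to\infty$ afterwards. Mark an annulus $(k,z)$, $n<k\le2n$, if $g^{k,z}\in E$, the path $\gamma$ meets $B(z,r_k)$, the sets $X,Y$ are outside $B(z,100r_k)$, and the weight satisfies $a\le\eps_0D$.

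With probability tending to $1$, half of the length of $\gamma$ is at distance more than $r_n$ from $X\cup Y$. On $\ev A_s(\delta)$ we have $\gamma\subset B(0,40)$. So by Lemma~\ref{l.scales}, with probability tending to $1$, each point of that half has $0.9\,n$ annuli in $E$ around it. At most $A'/\eps_0$ of them have weight above $\eps_0D$, since $\gamma$ crosses them all. The geodesic spends length at most $A'a$ in $B(z,r_k)$ for a marked $(k,z)$, because it could follow the circuit instead. Consequently, on $\ev A_s(\delta)$ and outside an event of vanishing probability,
\begin{equation}\label{e.many}
\sum_{(k,z)\text{ marked}}\frac aD\ge\frac n{4A'} .
\end{equation}

Consider a marked annulus, and let $g'$ be the field given by Lemma~\ref{l.force}. We check that $\ev A_s(\delta)$ for $g$ implies $\ev A_s(2\delta)$ for $g'$, outside an event whose probability vanishes as $s\to\infty$. Clearly $D_{g'}\le D_g$. The circuit in Lemma~\ref{l.force} surrounds the region where $g'\ne g$, so the distance from $X$ to $\partial B(0,40)$ drops by at most $A'a$. By Theorem~\ref{t.compare}(d), this region is also surrounded by a cell network for $g$ of size at most $2\kappa A'a$. Cutting a chain for $g'$ at its first and last meetings with that network gives $N_g(X,Y)\le N_{g'}(X,Y)+2\kappa A'a$. As $a\le\eps_0D$, the implication follows.

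Passing from $g$ to $g'$ leaves $a$ and the normalization of $h$ unchanged, and does not decrease $\min(a/D,1)$. The Dirichlet norm is scale invariant, $\ev F$ is finite, and $|(g^{k,z},f)_\nabla|\le M$. Thus the Cameron--Martin densities of these shifts are bounded by a constant on the events in question. Taking expectations in~\eqref{e.many} and changing variables, we get
\begin{equation}\label{e.shift}
\frac{\Pb{\ev A_s(\delta)}-o(1)}{4A'}\le\frac{O(1)}n\sum_{k=n+1}^{2n}
\E\Bigl[1_{\ev A_s(2\delta)}\sum_{z}\min(a/D,1)\Bigr],
\end{equation}
where the inner sum is over those $z\in r_k\Z^2\cap B(0,41)$ such that $g$ gains $b$ at $(k,z)$.

Fix $k$, and split $r_k\Z^2$ into $O(1)$ classes in each of which the disks $B(z,31r_k)$ are disjoint. For one class, use the bridges given by the gains, and bridge the rest of $\gamma$ by Theorem~\ref{t.compare}(c). All the networks are smaller than $X$ and $Y$, so Lemma~\ref{l.fill}(a) yields a cell network meeting both. Therefore
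$$
N_g(X,Y)\le\kappa D-b\sum_z a+o(e^{\xi s}),
$$
where the sum is over that class and the error is in probability. On $\ev A_s(2\delta)$ this forces $\sum_za/D\le2\delta/b+o(1)$. For fixed $n$, the inner sum in~\eqref{e.shift} is bounded by a constant, so the errors do not contribute as $s\to\infty$. This proves~\eqref{e.rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.equal}]
Let $\delta$ be small, and let $n$ be a large constant multiple of $\log(1/\delta)$. Use units of $e^{\xi s}$. For large $s$, outside an event of probability $p/4$, we may assume three things. The conclusion of Lemma~\ref{l.scales} holds for regular annuli. Paths in $B(0,41)$ of diameter at least $1/4$ have length at least $\delta^{1/4}$. The conclusions of Theorem~\ref{t.compare}(c,d) hold with very small $\eta$.

Suppose that $g=h+s$ is not $(\kappa-\delta)$-good in case $(+)$, and let $P$ be a witness. Bridging the remaining parts of $P$, as in Lemma~\ref{l.short}, we find that
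\begin{equation}\label{e.extremal}
\size(W)\ge\kappa\len(P')-4A\delta
\end{equation}
for every subpath $P'$ and every cell network $W$ within distance $1$ of $P$ whose filling contains the endpoints of $P'$.

Let $x\in P$, and consider the regular annuli around $x$ with $k\in(n,2n]$. Let $a_k$ be their weights, and let $\sigma_k$ be the sum of those weights with index larger than $k$. A subpath of length at least $\sigma_k/A$ lies in $B(z_k(x),13r_k)$. By Theorem~\ref{t.compare}(d), this disk lies in the filling of a cell network of size at most $2\kappa Aa_k$. So~\eqref{e.extremal} gives $\sigma_k\le O(a_k+\delta)$. If all the $a_k$ were at least $\delta$, the sums $\sigma_k$ would grow geometrically as $k$ decreases. By our choice of $n$ they would exceed $3A^2$, contradicting $\len(P)\le3A$. Hence $B(x,10\,r_{2n})$ lies in the filling of a cell network in $B(x,r_n)$ of size $O(\delta)$.

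Take a subpath $P'$ of length $\delta^{1/2}$, and let $X,Y$ be dyadic squares of side $r_{2n}$ containing its endpoints. They are disjoint, for otherwise one of the networks just found would violate~\eqref{e.extremal}. Consider a shortest chain of cells from $X$ to $Y$. If it stays within distance $1$ of $P$, we add the networks at its two ends and obtain $N_g(X,Y)\ge\kappa\delta^{1/2}-O(\delta)$ from~\eqref{e.extremal}. If it does not, then Theorem~\ref{t.compare}(c) in case $(-)$ shows that its length is at least a constant times $\delta^{1/4}$, and the same bound holds. Also,
$$
D_g(X,Y)\le\delta^{1/2}\le\tfrac12\, D_g\bigl(X,\partial B(0,40)\bigr).
$$
So $\ev A_s(O(\delta^{1/2}))$ occurs for the pair $X,Y$.

There are only $\delta^{-O(1)}$ such pairs. By Lemma~\ref{l.rare}, if $\delta$ is small enough then $h+s$ is $(\kappa-\delta)$-good with probability at least $1-p/2$ for all large $s$. This contradicts $\kappa=K_+$.
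\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Write $G_s:=e^{-\xi s}N_{h+s}$, and first let $X,Y$ be disjoint continua. Bridge a geodesic between them by Theorem~\ref{t.compare}(c), with $\eta$ less than their diameters. The resulting cell network meets both sets. So $G_s(X,Y)\le K_+D_h(X,Y)+o(1)$ in probability.

Next, bridge a shortest chain of cells. If it left a large disk $B(0,R)$, bridging its initial part would bound the $D_h$-distance from a neighborhood of $X$ to $\partial B(0,R-1)$, which is unlikely when $R$ is large. Hence the $D_h$-distance between the $2\eta$-neighborhoods of $X$ and $Y$ is at most $K_-G_s(X,Y)+o(1)$. By lower semicontinuity, $D_h(X,Y)\le K_-G_s(X,Y)+o(1)$. It follows that $K_+K_-\ge1$. By Theorem~\ref{t.equal}, \eqref{e.main} holds with $\kappa=K_+=1/K_-\in(0,\infty)$.

Every sequence of heights tending to infinity has a subsequence along which~\eqref{e.main} holds a.s.\ for all pairs of disjoint closed rational disks. The distance between small disks about $x$ and $y$ increases to $D_h(x,y)$ as the disks shrink. Also, a.s.\ every rational point lies in a cell. This gives convergence as lower semicontinuous functions. It also gives the lower bound in~\eqref{e.main} for two points $x\ne y$.

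For the upper bound, we join $x$ cheaply to a small circuit around it. Fix $K>K_+$, and $s_*\ge0$ above which $h+s$ is $K$-good with probability at least $1-p/2$. Let $k_0$ be large and $k_1:=\lceil s/Q\rceil$. With probability tending to $1$ as $k_0\to\infty$, the height of $(k,z_k(x))$ is at most
$$
t_k:=\max\bigl(s-2Qk,\ s_*+L\sqrt k\bigr)\qquad\text{for all }k\ge k_0 .
$$
Raise that height to $t_k$, and apply Lemma~\ref{l.step} with $n=\lfloor\sqrt k\rfloor$ and $R=45$. Apply it to the pieces of a shortest circuit between the radii $22r_k$ and $28r_k$, and to a shortest path from radius $40r_k$ to $B(z_{k+1}(x),r_{k+1})$. By the moment bounds, these are short enough for the lemma except with probability $O(k^{-2})$. By monotonicity we obtain cell networks for $h+s$, of size $O(k^{1/4}e^{\xi t_k})$, which surround $x$ at each scale and link consecutive scales.

The failure probabilities are summable in $k$. The total size for $k_0\le k\le k_1$ is $e^{\xi s}\bigl(O(e^{-\xi Qk_0})+o(1)\bigr)$. With high probability all the dyadic squares of side $64r_{k_1}$ that meet $B(x,200r_{k_1})$ are cells, and they join $x$ to the innermost network. Do the same at $y$. A chain from $\overline B(x,r_{k_0})$ to $\overline B(y,r_{k_0})$ crosses both outermost networks. So the upper bound follows from the case of continua by letting $k_0\to\infty$.
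\end{proof}

\appendix
\section{Some background on fillings and annuli}

\begin{proof}[Proof of Lemma~\ref{l.fill}]
Two disjoint compact connected sets in the plane have fillings that are nested or disjoint. Select one network for each filling that is maximal under inclusion. The selected fillings have the same union as before. When two of them meet, so do the networks. This proves (a).

In (b), each network lies in a disk of radius $3\eta$ that contains the corresponding piece, and so does its filling. Fillings are path connected. Replace each piece by a path in the filling with the same endpoints. This does not change the winding number about any point at distance more than $3\eta$ from the circuit. The new loop lies in the filling of the network given by (a). The complement of that filling is connected and unbounded, so the winding number vanishes on it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.scales}]
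As $x$ varies, there are $e^{O(n)}$ sequences $z_k=z_k(x)$, $n<k\le2n$. It therefore suffices to bound the failure probability for one sequence by $e^{-Cn}$, where $C$ is a large constant. Let $V_k:=z_k+r_kV$ and $V_k^+:=z_k+r_k\{2<|w|<64\}$. The sets $V_k^+$ are disjoint. Write $g^{k,z_k}=h^k+s+H_k$, where $h^k$ has height $0$.

The circles $\partial B(z_k,50r_k)$ are nested, so $H_k$ is a Gaussian random walk with steps of fixed mean and variance. Hence, for a large $L$,
\begin{equation}\label{e.var}
|H_{n+1}|+\sum_k|H_{k+1}-H_k|\le Ln
\end{equation}
except with probability $e^{-2Cn}$. This gives the second assertion. It also leaves only $e^{O(n)}$ possibilities for the sequence of integer parts $m_k:=\lfloor H_k\rfloor$.

Let $\psi_k$ be a rescaled smooth cutoff, equal to $1$ on $V_k$ and supported in $V_k^+$. Let $\phi_k$ be test functions of mean zero supported in $V_k$. For a smooth $u$ with average $\bar u_k$ on $V_k^+$, the Poincar\'e inequality gives
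$$
|(\phi_k,u)|=\bigl|\bigl(\phi_k,\psi_k(u-\bar u_k)\bigr)\bigr|
\le O(1)\,\bigl(\operatorname{Var}(h,\phi_k)\bigr)^{1/2}\,\|\nabla u\|_{L^2(V_k^+)} .
$$
Summing and applying Cauchy--Schwarz, we get
$$
\operatorname{Var}\Bigl(h,\sum_k\phi_k\Bigr)\le q\sum_k\operatorname{Var}(h,\phi_k)
$$
for an absolute constant $q\ge1$. Now use the Gaussian H\"older inequality~\cite[Theorem 1]{CDP}. It states that if the joint covariance of Gaussian vectors $X_k$ is at most $q$ times its block diagonal part, then $\E\prod F_k(X_k)\le\prod\|F_k(X_k)\|_q$ for all $F_k\ge0$. By martingale approximation, it applies to the fields $h^k|_V$.

The $\psi_k$ are orthogonal in the Dirichlet inner product and have equal norms. So $h'=\tilde h+\sum_k\chi_k\psi_k$, where the $\chi_k$ are i.i.d.\ Gaussians independent of $\tilde h$. The fields $h^k|_V$ and the differences $H_k-\chi_k$ are functions of $\tilde h$. Thus, given $\tilde h$, the $H_k$ are independent and have bounded densities. Put
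$$
F_k:=\int_{m_k}^{m_k+1}1\{h^k+s+t\notin E\}\,dt .
$$
Then $0\le F_k\le1$ and $\E F_k\le p$. For any set $I$ of scales,
$$
\Pb{g^{k,z_k}\notin E\text{ and }\lfloor H_k\rfloor=m_k\text{ for all }k\in I}
\le O(1)^{|I|}\,\E\prod_{k\in I}F_k\le\bigl(O(1)\,p^{1/q}\bigr)^{|I|}.
$$
Sum over the sets $I$ with $|I|\ge n/10$ and over the sequences $(m_k)$ allowed by~\eqref{e.var}. If $p$ is small enough, the sum is at most $e^{-2Cn}$.
\end{proof}

\end{document}
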